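# The scaling limits of general branching processes: a Lamperti–Grimvall theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all large-population scaling limits of single-type Crump–Mode–Jagers (CMJ) processes, and give a necessary and sufficient condition for convergence of the rescaled birth process. The reproduction point process is arbitrary: we assume no moments, no regular variation, no criticality and no independence within a life. The limits of the birth process correspond bijectively to a class of nonlocal Lévy–Khintchine functionals. When the mean generation time and mean life length are finite, we also prove pathwise convergence of the population size to a continuous-state branching process with immigration.

## 1. Introduction and results

### 1.1 The problem and previous work

For Galton–Watson processes, Lamperti [9] showed that the scaling limits are the continuous-state branching (CB) processes, and Grimvall [3] found the exact condition for convergence. For CMJ processes, where individuals reproduce at arbitrary ages, the known results treat particular reproduction laws or particular limits.

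- Sagitov [12] proved finite-dimensional convergence to stable CB processes under regular variation. Kaj and Sagitov [5] obtained non-Markovian limits of age-dependent particle systems.
- For binary births at constant rate, Lambert, Simatos and Zwart [8] proved functional convergence to the Feller diffusion. With heavy-tailed lives, the limits are local times of Lévy processes (Lambert and Simatos [7], Xu [18]).
- Xu [16], the starting point of this paper, proved functional convergence to CB processes with immigration (CBI processes). He assumed Poisson birth times and life-length moments of order greater than two. Multitype results for marked Hawkes reproduction are in [17].
- For Poisson reproduction (Hawkes processes), Jaisson and Rosenbaum [4] found rough square-root limits, and Xu [19] gave a full multivariate theory with measure kernels. Talarczyk [14] treated stable offspring numbers with i.i.d. birth ages. A superprocess construction of rough limits is in [20].
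- Schertzer and Simatos [13] identified three universality classes of CMJ trees.

To my knowledge, neither the set of all limits nor an exact convergence criterion was known for general reproduction. We give both. The main new step is Proposition 7: convergence of the population by itself forces compactness of the reproduction laws at exactly the right scale.

### 1.2 Setting

Let $\mathcal M$ be the space of Radon measures on $[0,\infty)$ with the vague topology. A random measure is *nonzero* if it is not almost surely zero. Let $\mathcal C$ be the nonnegative, continuous, compactly supported functions on $[0,\infty)$, and let $\mathcal D=\mathcal C\cap C^1$. Write $\theta_tg=g(t+\cdot)$, $1_T=1_{[0,T]}$, and $\|\cdot\|$ for the supremum norm. Convergence in law in $\mathcal M$, written $\Rightarrow$, is equivalent to convergence of Laplace functionals on $\mathcal C$. Tightness is equivalent to tightness of the mass of each $[0,T]$ (see [6]).

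In the $n$-th population, individuals have i.i.d. lives distributed as $(\xi_n,\zeta_n)$. The locally finite point process $\xi_n$ on $[0,\infty)$ lists the ages at childbearing, and $\zeta_n\in[0,\infty]$ is the life length. Their joint law is arbitrary, and any rescaling of time is included in it. We assume only that finitely many births occur in bounded time.

Start with $k_n\to\infty$ founders born at time $0$. Let $S_1\le S_2\le\cdots$ be all the birth times, founders included. For a normalisation $N_n\to\infty$, put
$$B_n=\frac1{N_n}\sum_i\delta_{S_i},\qquad 
\Psi_n(g)=N_n\Big(\mathbb E\prod_{x\in\xi_n}\Big(1-\frac{g(x)}{k_n}\Big)-1+\frac{g(0)}{k_n}\Big).$$
Here $g$ is measurable with compact support and $0\le g\le k_n$.

Fix $\varphi\in\mathcal D$ with $\varphi\le 1_{[0,1]}$ and $\varphi=1$ near $0$.

**Definition.** A *mechanism* is a functional on $\mathcal D$ of the form
$$\begin{aligned}\Psi(g)={}&a\,g(0)+c\,g(0)^2-d\,g'(0)-\int_{(0,\infty)}\big(g(x)-g(0)\varphi(x)\big)\,\pi(dx)\\&+\int_{\mathcal M\setminus\{0\}}\Big(e^{-\langle\mu,g\rangle}-1+g(0)\,(1\wedge\langle\mu,\varphi\rangle)\Big)\Lambda(d\mu).\end{aligned}\tag{1}$$
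Here $a\in\mathbb R$, $c,d\ge0$, and $\pi,\Lambda$ are positive measures such that, for all $T$,
$$\int_{(0,T]}x\,\pi(dx)+\int 1\wedge\Big(\mu[0,T]^2+\int_{[0,T]}x\,\mu(dx)\Big)\Lambda(d\mu)<\infty.\tag{2}$$
It is *conservative* if, for all $T,\varepsilon>0$, there is $g\in\mathcal D$ with $\|g\|\le\varepsilon$ and $\Psi(\theta_tg)>0$ for all $t\in[0,T]$.

Informally, $(d,\pi)$ describes the passage of time along a line of descent, and $c$ is a branching variance. The measure $\Lambda$ governs macroscopic broods, with $\mu$ the profile of the mother's ages at their births.

For $u\in\mathcal C$, put $u^\varepsilon=\varepsilon^{-1}\int_0^\varepsilon\theta_su\,ds\in\mathcal D$. We say that $u$ solves
$$\Psi(\theta_tu)=f(t),\qquad t\ge0,\tag{3}$$
if $\Psi(\theta_tu^\varepsilon)\to f(t)$ uniformly in $t$ as $\varepsilon\downarrow0$. For $u\in\mathcal D$, this is the ordinary meaning of (3).

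### 1.3 Results

**Theorem 1 (classification and convergence criterion).**

(a) Let $\Psi$ be a conservative mechanism. For each $f\in\mathcal C$, equation (3) has a unique solution $u_f\in\mathcal C$. There is a nonzero random measure $B^\Psi$ with
$$\mathbb Ee^{-\langle B^\Psi,f\rangle}=e^{-u_f(0)},$$
and its law determines $\Psi$.

(b) $B_n$ converges in law to a nonzero random measure **if and only if** $\Psi_n$ converges pointwise on $\mathcal D$ to a conservative mechanism $\Psi$. The limit is then $B^\Psi$.

(c) Every conservative mechanism arises in this way.

(d) Suppose the condition in (b) holds, but the founders arrive according to a point process $I_n$, independent of the lives, with $I_n/k_n\Rightarrow I$. Then $B_n$ converges to the random measure with Laplace functional $\mathbb Ee^{-\langle I,u_f\rangle}$.

In particular, we obtain the exact domains of attraction of the classical limits. Our sign convention for a CB process with mechanism $\psi$ is $\mathbb E_xe^{-zX_t}=e^{-xv_t}$, where $\dot v=-\psi(v)$ and $v_0=z$.

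**Corollary 2.** Let $X$ be a non-explosive CB process with mechanism $\psi$ and $X_0=1$. Then $B_n\Rightarrow X_t\,dt$ if and only if, for all $T,z>0$,
$$N_n\Big(\mathbb E\Big(1-\frac z{k_n}\Big)^{\xi_n[0,T]}-1+\frac z{k_n}\Big)\to\psi(z),\qquad 
N_n\,\mathbb E\Big[1\wedge\frac1{k_n}\int_{[0,T]}x\,\xi_n(dx)\Big]\to1.\tag{4}$$

Next let $P_n(t)$ be the number of individuals alive at time $t$. For $b_n\to\infty$, put $Z_n=b_n^{-1}P_n(t)\,dt$.

**Theorem 3 (all limits of the population size).**

(a) If $B_n\Rightarrow B$ and $(N_n/b_n)\mathbb P(\zeta_n>t)\,dt\to\nu$ in $\mathcal M$, then $Z_n\Rightarrow\nu*B$.

(b) The nonzero limits in law of sequences $Z_n$ are exactly the measures $\nu*B^\Psi$. Here $\Psi$ is a conservative mechanism, and $\nu=\nu_0\delta_0+\bar\nu(t)\,dt$ is a nonzero element of $\mathcal M$ with $\bar\nu$ nonincreasing.

Convergence of $P_n/b_n$ in the Skorokhod $J_1$ or $M_1$ topology implies convergence of $Z_n$. So all such functional limits belong to this list.

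The last theorem gives pathwise convergence in the setting of [16], for general reproduction. Here the lives are *not* rescaled in time, and $|\xi|$ denotes the total number of children.

**Theorem 4 (pathwise convergence).** Let $\gamma_n\to\infty$, $\gamma_n=O(k_n)$ and $N_n=k_n\gamma_n$. Assume:

- (H1) $N_n\big(\mathbb E(1-z/k_n)^{|\xi_n|}-1+z/k_n\big)\to\psi(z)$ for $z\geq 0$, where $\psi$ is the mechanism of a non-explosive CB process.
- (H2) $m_n=\mathbb E\xi_n$ converges weakly to a non-lattice probability measure $m$, and $\int x\,m_n(dx)\to\beta=\int x\,m(dx)<\infty$.
- (H3) $\zeta_n$ converges in law to $\zeta$, and $\mathbb E\zeta_n\to\eta=\mathbb E\zeta<\infty$.
- (H4) The founders arrive independently of the lives, and $I_n[0,\gamma_n\cdot]/k_n$ converges in law to $x_0$ plus a subordinator with Laplace exponent $\Phi$.

Let $X$ be the CBI process started at $x_0$, with branching mechanism $\psi/\beta$ and immigration mechanism $\Phi$. Every subsequence has a further subsequence with a coupling under which, almost surely,
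$$\frac{P_n(\gamma_nt_n)}{k_n}\to\frac\eta\beta X_t\quad\text{whenever }t_n\to t>0\text{ and }X\text{ is continuous at }t.$$
In particular, the finite-dimensional distributions converge on $(0,\infty)$. If $X$ is continuous, convergence in law holds uniformly on compact subsets of $(0,\infty)$.

Condition (H1) is Grimvall's condition. The only other moments assumed are the two first moments that appear in the limit. Time $0$ and the jump times must be excluded in general: $zk_n$ simultaneous births raise $P_n/k_n$ by $z$, whereas the limit jumps by $\eta z/\beta$. Outside the setting of Theorem 4, we prove convergence as random measures only.

### 1.4 Examples

The mechanism $\psi(g(0))-g'(0)$ gives CB processes. With $\Lambda=0$ and $c>0$, equation (3) is of the Riccati–Volterra type found for Hawkes processes in [19]. The rough case is $d=0$ and $\pi(dx)\propto x^{-1-\alpha}dx$.

There are many more limits, even for a fixed critical law. Let $0<p<q<\min(2p,p+1)$. Let $W>0$ have a regularly varying tail of index $-q$, with $\mathbb EW^p=1$. Let $\sigma$ be any probability measure on $(0,1]$ whose support contains $1$. Given $W$, an individual has a Poisson$(W^p)$ number of children, at ages $WU_i$, where the $U_i$ are i.i.d. with law $\sigma$.

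Divide time by $n^{1/p}$, and take $k_n=n$ and $N_n=1/\mathbb P(W>n^{1/p})$. Then $\Psi_n(g)=N_n\mathbb EF(W/n^{1/p})$, where
$$F(r)=\exp\Big(-r^p\int g(rs)\,\sigma(ds)\Big)-1+r^pg(0).$$
Since $|F(r)|\le C\min(r^{2p}+r^{p+1},r^p)$, Karamata's theorem gives
$$\Psi_n(g)\to\Psi(g)=q\int_0^\infty F(r)\,r^{-1-q}\,dr.$$
This mechanism is conservative, because it is positive on every nonzero nonincreasing $g$.

Different shapes $\sigma$ give different measures $\Lambda$, and hence different limits. Indeed, $\partial_s^2\Psi(g+sh)=2ch(0)^2+\int\langle\mu,h\rangle^2e^{-\langle\mu,g+sh\rangle}\Lambda(d\mu)$ for $s>0$, and this Laplace transform in $g$ determines $\Lambda$. The binary heavy-tailed model of [7, 18] corresponds to $p=1$ and uniform $\sigma$.

## 2. The discrete mechanisms

We often drop the index $n$ from $k,N,\xi$, and write $\xi_T=\xi[0,T]$. Sections 2 and 4 concern only the laws of the $\xi_n$, and do not use non-explosion.

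Whenever the arguments are bounded by $k$, the following hold.

- **(P1)** If $g\le h$ and $g(0)=h(0)$, then $\Psi_n(g)\ge\Psi_n(h)$.
- **(P2)** $\Psi_n(sg)\le s\Psi_n(g)$ for $s\in[0,1]$.

The first is immediate. The second follows from convexity of $s\mapsto\prod(1-sy_i)$, where $y_i=g(x_i)/k$ and the $x_i$ are the atoms of $\xi$.

By (1), every mechanism satisfies (P1), (P2) and
$$\Psi(g+h)\ge\Psi(g)+\Psi(h).\tag{5}$$
On functions supported in $[0,T]$, it splits as $\Psi=\ell+R$, where $\ell$ is linear and $C^1$-continuous, and
$$R(g)=cg(0)^2+\int\big(e^{-\langle\mu,g\rangle}-1+\langle\mu,g\rangle1_{\{\mu[0,T]\le1\}}\big)\Lambda(d\mu).\tag{6}$$
By (2), $R$ is uniformly continuous in the supremum norm on bounded sets of nonnegative functions.

Put $\Delta_n(g)=\Psi_n(2g)-2\Psi_n(g)$. Colour the children independently, child $i$ being red with probability $y_i$, blue with probability $y_i$, and otherwise uncoloured. Inclusion–exclusion gives
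$$\Delta_n(g)=N\,\mathbb P(\text{both colours occur}).$$
So $\Delta_n$ is increasing in $g$. Moreover, for $g\le k/4$ and an absolute constant $c_0>0$,
$$\Delta_n(g)\ge c_0N\,\mathbb E\Big[1\wedge\sum_{i\ne l}y_iy_l\Big].\tag{7}$$
Indeed, if $\sum y_i\le1$, the conditional probability of exactly one red and one blue child is at least $e^{-4}\sum_{i\neq l} y_iy_l$. Otherwise, discard children until $3/4\le\sum y_i\le1$. The remaining children satisfy $\sum_{i\ne l}y_iy_l\ge3/8$.

For fixed $T$, define
$$\pi_n(dx)=\frac Nk1_T(x)\,\mathbb E[\xi(dx);\ \xi_T\le k],\qquad a_n=\frac Nk-\pi_n[0,T].$$
Call the sequence *bounded* if the following hold for all large $T$:
$$\sup_nN\,\mathbb E\Big[1\wedge\frac{\xi_T(\xi_T-1)}{k^2}\Big]<\infty,\qquad\lim_{K\to\infty}\sup_nN\,\mathbb P(\xi_T>Kk)=0,\tag{B1}$$
$$\sup_n\Big(|a_n|+\int x\,\pi_n(dx)\Big)<\infty.\tag{B2}$$
By (7), a sufficient condition for (B1) is
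$$\lim_{\delta\downarrow0}\limsup_n\Delta_n(\delta1_T)=0.\tag{8}$$

Write $\Psi_n(g1_T)=\ell_n(g)+R_n(g)$, where
$$\ell_n(g)=a_ng(0)-\int(g(x)-g(0))\,\pi_n(dx),$$
$$R_n(g)=N\,\mathbb E\Big[\prod_{x_i\le T}(1-y_i)-1+1_{\{\xi_T\le k\}}\sum_{x_i\le T}y_i\Big].$$

**Lemma 5.** Under (B1), the $R_n$ are uniformly bounded and uniformly equicontinuous in the supremum norm on each set $\{0\le g\le H\}$.

*Proof.* Each partial derivative of $\prod(1-y_i)-1+\sum y_i$ lies in $[0,(\xi_T-1)H/k]$. Hence, if $\|g-h\|\le\delta$,
$$|R_n(g)-R_n(h)|\le H\delta N\,\mathbb E\Big[\frac{\xi_T(\xi_T-1)}{k^2};\ \xi_T\le k\Big]+N\,\mathbb E\Big[1\wedge\frac{\delta\xi_T}k;\ \xi_T>k\Big].$$
Now use (B1) and $R_n(0)=0$. ∎

For a bounded sequence, the $\Psi_n$ are therefore equicontinuous in the $C^1$ norm on functions with a common compact support.

**Lemma 6.** If $\Psi_n\to\Psi$ on $\mathcal D$ for a mechanism $\Psi$, then the sequence is bounded. Consequently, $\Psi_n(g_n)\to\Psi(g)$ whenever $g_n\to g$ in $C^1$, with $g_n\in\mathcal D$ supported in a common compact set.

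*Proof.* Take $g\in\mathcal D$ with $g\ge1_T$. Then $\Delta_n(\delta1_T)\le\Delta_n(\delta g)\to\Psi(2\delta g)-2\Psi(\delta g)$, which gives (8).

Next take $g\in\mathcal D$ with $g(x)=x$ on $[0,T]$. By (P1) and Lemma 5,
$$\Psi_n(g)\le\Psi_n(g1_T)=-\int x\,\pi_n(dx)+O(1).$$
This bounds $\int x\,\pi_n(dx)$. Finally, for $T\ge1$, the identity $\Psi_n(\varphi)=a_n+O(1)$ bounds $a_n$. ∎

## 3. Convergence of the population forces boundedness

For $f\in\mathcal C$, define $v_n^f$ by
$$\big(1-v_n^f(t)/k\big)^k=\mathbb Ee^{-\langle B_n,\theta_tf\rangle}.$$
This function is continuous and vanishes to the right of the support of $f$. Conditioning on the life of one founder gives
$$1-\frac{v_n^f(t)}k=e^{-f(t)/N}\,\mathbb E\prod_{x\in\xi}\Big(1-\frac{v_n^f(t+x)}k\Big).$$
Equivalently,
$$\Psi_n(\theta_tv_n^f)=N\big(e^{f(t)/N}-1\big)\big(1-v_n^f(t)/k\big).\tag{9}$$
The right side is nonnegative and bounded uniformly in $n$ and $t$.

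If $B_n\Rightarrow B$, then
$$v_n^f\to u_f\ \text{ uniformly},\qquad u_f(t):=-\log\mathbb Ee^{-\langle B,\theta_tf\rangle}.\tag{10}$$
Indeed, $\langle B_n,\theta_{t_n}f\rangle$ converges in law to $\langle B,\theta_tf\rangle$ whenever $t_n\to t$. Since $B$ is locally finite, $u_f\in\mathcal C$, and $\|u_{\delta f}\|\to0$ as $\delta\downarrow0$.

**Proposition 7.** If $B_n\Rightarrow B$ and $B$ is nonzero, then the sequence is bounded.

*Proof.* Choose $f_0\in\mathcal C$, supported in some $[0,T_0]$, with $u_{f_0}(0)>0$. Put $w_n=v_n^{f_0}$. There are constants $\kappa,C_0>0$ such that, for large $n$ and all $t$,
$$w_n(0)\ge\kappa,\qquad\|w_n\|\le C_0,\qquad\Psi_n(\theta_tw_n)\le C_0.$$
Fix $T\ge T_0$.

*Step 1: (B1).* Fix $\varepsilon\in(0,1/2)$. Take $f\in\mathcal C$ positive on $[0,2T_0+T+1]$, and put $v_n=v_n^f$. The measure $B$ charges $[0,T_0]$ with positive probability, so $u_f>0$ on $[0,T_0+T+1]$. After multiplying $f$ by a small constant, there is $\delta>0$ such that, for large $n$,
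$$\delta\le v_n\le\varepsilon\kappa\quad\text{on }[0,T_0+T+1].$$

Let $r_n$ be the maximum of $w_n/v_n$ on $[0,T_0]$, attained at $t_n$. Then $1/\varepsilon\le r_n\le C_0/\delta$. Put $g=\theta_{t_n}v_n$. We have $\theta_{t_n}w_n\le r_ng$, with equality at $0$. By (P1), $\Psi_n(r_ng)\le C_0$, and then (P2) gives $\Psi_n(2g)\le2\varepsilon C_0$. Also $\Psi_n(g)\ge0$ by (9). Therefore
$$\Delta_n(\delta1_T)\le\Delta_n(g)\le2\varepsilon C_0.$$
Since $C_0$ does not depend on $\varepsilon$, this proves (8).

*Step 2: two bounds on $\ell_n$.* Let $\lambda>0$ and $e_\lambda(x)=e^{-\lambda x}$. Choose $t$ maximising $e^{\lambda t}w_n(t)$, and put $y=w_n(t)\in[\kappa e^{-\lambda T_0},C_0]$. Then $\theta_tw_n\le ye_\lambda1_T$, with equality at $0$. By (P1) and Lemma 5, $C_0\ge y\,\ell_n(e_\lambda)-O(1)$. Hence
$$\sup_n\ell_n(e_\lambda)<\infty\quad\text{for each }\lambda>0.\tag{11}$$

Take $v_n$ from Step 1, for any one value of $\varepsilon$. By (9) and (P1),
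$$0\le\Psi_n(\theta_tv_n)\le\Psi_n(1_T\theta_tv_n)=\ell_n(\theta_tv_n)+O(1),$$
uniformly in $t$. Put $g_n=\int_0^1\theta_tv_n\,dt$. Integration gives
$$\inf_n\ell_n(g_n)>-\infty.\tag{12}$$
By (10), $g_n$ converges in $C^1$ to a function $g$ that is positive on $[0,T]$.

*Step 3: (B2).* Suppose $s_n=|a_n|+\int x\,\pi_n(dx)\to\infty$ along a subsequence. We may assume that $a_n/s_n\to a$ and $x\pi_n(dx)/s_n\to\rho(dx)$ weakly on $[0,T]$. Then $|a|+\rho[0,T]=1$. Dividing (11) by $s_n$ gives
$$a+\lambda\rho\{0\}+\int_{(0,T]}\frac{1-e^{-\lambda x}}x\,\rho(dx)\le0\quad\text{for all }\lambda>0.$$
Let $\lambda\to\infty$. Then $\rho\{0\}=0$ and $a+\int x^{-1}\rho(dx)\le0$. Dividing (12) by $s_n$ gives
$$\Big(a+\int x^{-1}\rho(dx)\Big)g(0)\ge\int g(x)\,x^{-1}\rho(dx).$$
Since $g>0$ on $[0,T]$, this forces $\rho=0$ and then $a=0$, a contradiction. ∎

## 4. The Lévy–Khintchine formula

**Proposition 8.** A bounded sequence has a subsequence along which $\Psi_n$ converges on $\mathcal D$ to a mechanism.

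*Proof.* By equicontinuity and separability, we may assume that $\Psi_n$ converges on $\mathcal D$ to some finite functional $\Psi$.

Put $\Lambda_n=N\,\mathbb P(\xi/k\in\cdot)$. By (B1), these measures are bounded and tight outside each neighbourhood of $0$ in $\mathcal M$. Apply Prokhorov's theorem and a diagonal argument. Along a subsequence, we obtain a measure $\Lambda$ on $\mathcal M\setminus\{0\}$ and decreasing neighbourhoods $U_j\subset\{\mu:\mu[0,j]\le1/j\}$ of $0$, such that $\Lambda_n\to\Lambda$ weakly on each $U_j^c$.

The integral over $U_j^c$, against $\Lambda_n$, of the second integrand in (2) is at most
$$N\,\mathbb E\Big[1\wedge\frac{\xi_T(\xi_T-1)}{k^2}\Big]+\frac{\Lambda_n(U_j^c)}k+\int x\,\pi_n(dx).$$
The upper limit in $n$ is bounded independently of $j$. Replacing $[0,T]$ by $[0,T)$ makes the integrand lower semicontinuous. As $T$ is arbitrarily large, $\Lambda$ satisfies (2).

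Fix $g\in\mathcal D$ supported in $[0,T]$, with $T\geq1$ large. Let $j\ge T$ and $E_j=\{\xi/k\in U_j\}$. On $E_j^c$ we may replace $\prod(1-y_i)$ by $e^{-\langle\xi,g\rangle/k}$. The difference tends to zero uniformly in $\xi$, and $N\,\mathbb P(E_j^c)$ is bounded in $n$.

On $E_j$, Bonferroni's inequalities give
$$\prod(1-y_i)-1=-\frac{\langle\xi,g\rangle}k+\frac{1+O(1/j)}{2k^2}\sum_{i\ne l}g(x_i)g(x_l).$$
By (B1), the $O(1/j)$ term contributes $O(1/j)$ to $\Psi_n(g)$. Next,
$$|g(x)g(y)-g(0)^2\varphi(x)\varphi(y)|\le C(x+y)1_T(x)1_T(y).$$
Since $\xi_T\le k/j$ on $E_j$, making this replacement changes $\Psi_n(g)$ by at most $Cj^{-1}\int x\,\pi_n(dx)=O(1/j)$. This is why the quadratic term in (1) is local.

Let $F_g(\mu)$ denote the bounded continuous integrand in the second line of (1). We have shown that
$$\begin{aligned}\Psi_n(g)={}&a_{nj}g(0)+c_{nj}g(0)^2-\int\frac{g(x)-g(0)\varphi(x)}x\,\rho_{nj}(dx)\\&+\int_{U_j^c}F_g\,d\Lambda+O(1/j)+o(1),\end{aligned}$$
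where $o(1)$ refers to $n\to\infty$ with $j$ fixed. The real number $a_{nj}$ does not depend on $g$, and
$$c_{nj}=\frac N{2k^2}\mathbb E\Big[\sum_{i\ne l}\varphi(x_i)\varphi(x_l);E_j\Big],\qquad\rho_{nj}(dx)=\frac Nk\,x1_j(x)\,\mathbb E[\xi(dx);E_j].$$

By (B1) and (B2), the $c_{nj}$ are bounded and the $\rho_{nj}$ are locally bounded, uniformly in $n$ and large $j$. Taking $g=\varphi$ bounds $\limsup_n|a_{nj}|$ uniformly in large $j$. Let $n\to\infty$ and then $j\to\infty$, along subsequences on which these quantities converge to $a,c,\rho$. The quotient $(g-g(0)\varphi)/x$ extends continuously to $0$, with value $g'(0)$. So we obtain (1), with $d=\rho\{0\}$ and $\pi(dx)=x^{-1}\rho(dx)$ on $(0,\infty)$. ∎

**Proposition 9.** Every mechanism is the limit of $\Psi_n$ for some sequence of non-explosive CMJ processes.

*Proof.* Take $k=n$. Choose sets $L_k\uparrow\mathcal M\setminus\{0\}$ with $\Lambda(L_k)\le\sqrt k$. Define a finite measure on counting measures by adding the weights below. Let $N$ be its total mass, and let $\xi$ have the normalised law.

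| Ages at childbearing | Weight |
|---|---|
| no children | $a^+k+ck^2+k\int_{L_k}(1\wedge\langle\mu,\varphi\rangle)\Lambda(d\mu)$ |
| $2\delta_0$ | $a^-k+ck^2$ |
| $\delta_{d/k}$ | $k^2$ |
| $\delta_x$, for $1/k<x\le k$ | $k\varphi(x)\pi(dx)$ |
| $\delta_0+\delta_x$, for $1/k<x\le k$ | $k(1-\varphi(x))\pi(dx)$ |
| $\delta_0$ plus a Poisson process of intensity $k\mu$, for $\mu\in L_k$ | $\Lambda(d\mu)$ |

Write $y=g(0)/k$. Per unit weight, the six rows contribute to $\Psi_n(g)$, respectively,
$$y,\quad y^2-y,\quad\frac{g(0)-g(d/k)}k,\quad\frac{g(0)-g(x)}k,\quad-\frac{(1-y)g(x)}k,\quad(1-y)(e^{-\langle\mu,g\rangle}-1).$$
Summing gives $\Psi_n(g)\to\Psi(g)$.

Finally, add $1/N$ to every age. This excludes explosion, and replaces $\Psi_n(g)$ by $\Psi_n(\theta_{1/N}g)+\frac Nk(g(0)-g(1/N))$. By Lemma 6, the limit is unchanged. ∎

## 5. Proof of Theorem 1

We combine compactness with a comparison principle, in the spirit of the Barles–Souganidis method for monotone schemes [1].

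**Lemma 10 (comparison).** Let $\Gamma$ be either a mechanism, with $p,q\in\mathcal D$, or $\Psi_n$, with $p,q\in\mathcal C$ bounded by $k$. Suppose $p$ is supported in $[0,T]$ and
$$\Gamma(\theta_tq)>\max\{0,\Gamma(\theta_tp)\}\quad\text{for all }t\in[0,T].$$
Then $p\le q$.

*Proof.* Let $s$ be the largest number in $[0,1]$ with $sp\le q$. If $s<1$, compactness gives $t\in[0,T]$ with $sp(t)=q(t)$. Then (P1) and (P2) give $\Gamma(\theta_tq)\le\Gamma(s\theta_tp)\le s\Gamma(\theta_tp)$, a contradiction. ∎

**Lemma 11.** If $\Psi$ is conservative, (3) has at most one solution.

*Proof.* Let $u,\tilde u$ be solutions supported in $[0,T]$. Take $g$ as in the definition of conservativeness. By continuity, $\inf_{t\le T}\Psi(\theta_tg)>0$. By (5), Lemma 10 applies to $p=u^\varepsilon$ and $q=\tilde u^\varepsilon+g$ for small $\varepsilon$. Hence $u\le\tilde u+g$. As $\|g\|$ is arbitrarily small, $u\le\tilde u$. Now exchange $u$ and $\tilde u$. ∎

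**Lemma 12.** If $\Psi_n\to\Psi$ for a mechanism $\Psi$, and $B_n\Rightarrow B$, then the functions $u_f$ in (10) solve (3).

*Proof.* Write $v_n=v_n^f$. The linear part $\ell_n$ commutes with averaging, so
$$\Big|\Psi_n(\theta_tv_n^\varepsilon)-\frac1\varepsilon\int_0^\varepsilon\Psi_n(\theta_{t+s}v_n)\,ds\Big|\le\sup_{s\le\varepsilon}\big|R_n(\theta_tv_n^\varepsilon)-R_n(\theta_{t+s}v_n)\big|.$$
The $v_n$ are equicontinuous by (10). So by Lemmas 5 and 6, the right side tends to zero as $\varepsilon\downarrow0$, uniformly in $n$ and $t$. For fixed $\varepsilon$, we have $v_n^\varepsilon\to u_f^\varepsilon$ in $C^1$. By (9) and Lemma 6, the left side converges to $|\Psi(\theta_tu_f^\varepsilon)-f^\varepsilon(t)|$. Finally, $f^\varepsilon\to f$ uniformly. ∎

**Lemma 13.** Let $B$ be a random element of $\mathcal M$. Suppose that, for a mechanism $\Psi$ and every $f\in\mathcal C$, the function $u_f(t)=-\log\mathbb Ee^{-\langle B,\theta_tf\rangle}$ solves (3). Then $B$ is nonzero, $\Psi$ is conservative, and the law of $B$ determines $\Psi$.

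*Proof.* If $B=0$, then $u_f=0$, contradicting (3) for $f\ne0$.

Take $f$ positive on $[0,T]$. For small $\delta$, and then small $\varepsilon$, the function $g=u_{\delta f}^\varepsilon$ has arbitrarily small norm and satisfies $\Psi(\theta_tg)>0$ on $[0,T]$. So $\Psi$ is conservative.

Let $\tilde\Psi$ be a second mechanism with the same property. Split both as in (6), on an interval containing the support of $f$. Put $u=u_f$, and take $p\in\mathcal D$ supported in $[0,T]$. For $s\geq0$, the function $u+sp$ solves the $\Psi$-equation with right side
$$f_s(t)=f(t)+s\ell(\theta_tp)+R(\theta_t(u+sp))-R(\theta_tu).$$
This is continuous and equals $f$ beyond $T$. For small $s$ it is positive on $[0,T]$. So $f_s\in\mathcal C$, and $u+sp=u_{f_s}$ by Lemma 11. Therefore $u+sp$ also solves the $\tilde\Psi$-equation with right side $f_s$. Evaluating at $t=0$ gives
$$s\ell(p)+R(u+sp)-R(u)=s\tilde\ell(p)+\tilde R(u+sp)-\tilde R(u)$$
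for small $s>0$. By (6), both sides are holomorphic in $\operatorname{Re}s>0$, so equality holds at $s=1$. Replace $f$ by $\delta f$ and let $\delta\downarrow0$. This gives $\Psi(p)=\tilde\Psi(p)$. ∎

*Proof of Theorem 1.* Suppose $\Psi_n\to\Psi$ with $\Psi$ conservative. Fix $f\in\mathcal C$ supported in $[0,T]$, fix $\varepsilon>0$, and take $g$ as in the definition of conservativeness. By Lemma 6, $\Psi_n(\theta_tg)$ is bounded below by a positive constant for $t\le T$ and large $n$. By (9) and Lemma 10, there is $\delta>0$ with $v_n^{\delta f}\le g\le\varepsilon$ for large $n$. Thus
$$\mathbb Ee^{-\delta\langle B_n,f\rangle}\ge1-\varepsilon,$$
and $(B_n)$ is tight. By Lemmas 11 and 12, all its limit points have the same law, described by (3). Together with Proposition 9 and Lemma 13, this proves (a), (c) and sufficiency in (b).

Conversely, suppose $B_n\Rightarrow B$ with $B$ nonzero. By Propositions 7 and 8, every subsequence has a further subsequence along which $\Psi_n$ converges to a mechanism. By Lemmas 12 and 13, this mechanism is conservative and is determined by the law of $B$. Hence the whole sequence converges.

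In (d), the Laplace functional is $\mathbb E\exp\langle I_n,\log(1-v_n^f/k)\rangle$. By (10), it converges to $\mathbb Ee^{-\langle I,u_f\rangle}$. Tightness follows from $\|u_{\delta f}\|\to0$. ∎

## 6. Proofs of Corollary 2 and Theorem 3

*Proof of Corollary 2.* The functional $\Psi_\psi(g)=\psi(g(0))-g'(0)$ is a mechanism, with $\Lambda$ carried by multiples of $\delta_0$. The classical occupation formula says that $u(t)=-\log\mathbb E\exp(-\int f(t+s)X_s\,ds)$ solves $-u'+\psi(u)=f$. (It follows from the Markov property by taking Riemann sums.) By Lemma 13, $\Psi_\psi$ is conservative and $B^{\Psi_\psi}$ has the law of $X_t\,dt$. So we must show that (4) is equivalent to $\Psi_n\to\Psi_\psi$.

Suppose $\Psi_n(g)\to\psi(g(0))-dg'(0)$ on $\mathcal D$, for some $d\ge0$. The functions $z1_T$ and $zx1_T$ each lie between two elements of $\mathcal D$ that agree with them near $0$. By (P1), the convergence extends to these functions. This gives the first limit in (4). For $h(x)=x1_T(x)$, it also gives $\Psi_n(h)\to-d$ and $\Delta_n(h)\to0$. With $y_i=h(x_i)/k\le1/4$,
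$$\Big|1-\prod(1-y_i)-1\wedge\sum y_i\Big|\le2\Big(1\wedge\sum_{i\ne l}y_iy_l\Big).$$
So by (7), the second expression in (4) tends to $d$. Taking $d=1$ proves necessity.

Conversely, assume (4). The first limit gives (8). It also bounds $a_n$, since $\Psi_n(1_T)=a_n+O(1)$. The second limit bounds $\int x\,\pi_n(dx)$. So the sequence is bounded. Let $\Psi$ be any subsequential limit given by Proposition 8.

If $g\in\mathcal D$ satisfies $g\le z$ and equals $z$ near $0$, then $z1_\varepsilon\le g\le z1_T$ for suitable $\varepsilon,T$. By (P1), $\Psi(g)=\psi(z)$. Comparing two ordered functions of this kind in (1) shows that $\pi=0$ and that $\Lambda$ is carried by multiples of $\delta_0$. Thus $\Psi(g)=\psi(g(0))-dg'(0)$, and the first part of the proof gives $d=1$. ∎

From now on, list individuals by repeatedly selecting the earliest-born unlisted founder or child of a listed individual, with a fixed rule for ties. Their lives $(\xi_i,\zeta_i)$ are i.i.d., and $S_i$ is determined by the founders' arrivals and the first $i-1$ lives. After extinction, add independent lives with $S_i=\infty$.

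*Proof of Theorem 3.* (a) Put $\nu_n=(N/b_n)\mathbb P(\zeta_n>t)\,dt$. For $f\in\mathcal C$ supported in $[0,T]$,
$$\langle Z_n-\nu_n*B_n,f\rangle=\sum_i\frac1{b_n}\int f(S_i+t)\big(1_{\{\zeta_i>t\}}-\mathbb P(\zeta_n>t)\big)\,dt.$$
The summands are martingale differences. The sum over $i\le MN$ has variance at most $M\|f\|^2T\nu_n[0,T]/b_n\to0$. The other summands vanish when $B_n[0,T]\le M$. So the difference tends to zero in probability. Convolution is continuous on $\mathcal M^2$, which proves (a).

(b) Suppose $Z_n\Rightarrow Z$ with $Z$ nonzero, and put $N=b_n/\mathbb E[\zeta_n\wedge1]\geq b_n$. Then $\nu_n[0,1]=1$, and $\nu_n[0,T]\le T$ for $T\ge1$. On the event $B_n[0,T]\ge M$,
$$Z_n[0,T+1]\ge b_n^{-1}\sum_{i\le MN}(\zeta_i\wedge1).$$
The right side has mean tending to $M$ and variance at most $M/b_n$. So tightness of $Z_n$ implies tightness of $B_n$.

Along a subsequence, $B_n\Rightarrow B$ and $\nu_n\to\nu$. By (a), $Z$ has the law of $\nu*B$, so $B$ and $\nu$ are nonzero. Theorem 1 identifies $B$. Helly's theorem, applied to the nonincreasing densities of the $\nu_n$, gives the form of $\nu$.

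To realise a given pair $(\Psi,\nu)$, use Proposition 9 and $b_n=\sqrt N$. Take $\zeta_n$ independent of $\xi_n$, with tail equal to $1$ for $t<\nu_0/\sqrt N$, and to $1\wedge(\bar\nu(t+)/\sqrt N)$ afterwards. ∎

## 7. Proof of Theorem 4

We follow Nerman's "coming generation" [11], written as a time-changed random walk as in Lamperti's representation. We then identify the local birth rate by the Choquet–Deny argument from Feller's proof of the renewal theorem [2, Ch. XI]. The following maximal inequality takes the place of higher moments.

**Lemma 14.** Let $F_1,\dots,F_r$ be independent random functions from a finite interval of integers to $[0,\kappa]$. Suppose each is first nondecreasing and then nonincreasing. Suppose also that $\sum_i\mathbb E\|F_i\|^2\le V$ and $\max_j\sum_i\mathbb EF_i(j)\le V$. Then
$$e:=\mathbb E\max_j\Big|\sum_i\big(F_i(j)-\mathbb EF_i(j)\big)\Big|$$
satisfies $e^4\le C\kappa V(V+e)$, with $C$ absolute. In particular, $e\to0$ if $\kappa\to0$ with $V$ bounded.

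*Proof.* We use two standard inequalities [10, 15]. Symmetrisation gives $e\le2\mathbb E\max_j|\sum_i\epsilon_iF_i(j)|$, with independent random signs $\epsilon_i$. Given the $F_i$, Dudley's inequality bounds the expected maximum by $C\int_0^\varrho\sqrt{\log\mathcal N(x)}\,dx$. Here $\mathcal N(x)$ is the Euclidean covering number of the set formed by $0$ and the vectors $F(j)\in\mathbb R^r$, and $\varrho=\max_j|F(j)|$.

Put $Q=\sum_i\|F_i\|^2\ge\varrho^2$. Let $\tau(j)$ be the sum over $i$ of $\|F_i\|$ times the variation of $F_i$ up to $j$. Then $0\le\tau\le2Q$ and $|F(j)-F(j')|^2\le|\tau(j)-\tau(j')|$. Hence $\mathcal N(x)\le2+2Q/x^2$, and the integral is at most $CQ^{1/4}\varrho^{1/2}$.

Finally, $\varrho^2\le\kappa\max_j\sum_iF_i(j)$, so $\mathbb E\varrho^2\le\kappa(V+e)$. Hölder's inequality completes the proof. ∎

Let $A(t)$ count the individuals born by time $t$, and put $L_n(s)=k^{-1}\sum_{i\le Ns}(|\xi_i|-1)$. The number of children still to be born to these individuals is
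$$G(t)=\sum_{S_i\le t}\xi_i(t-S_i,\infty)=I_n[0,t]+kL_n(A(t)/N).\tag{13}$$
By (H1), $\mathbb E(1-z/k)^{kL_n(1)}\to e^{\psi(z)}$. So $L_n$ converges in the Skorokhod space to a Lévy process $L$ with no negative jumps, as in [3].

**Step 1: truncation and cumulative births.** Apply (7) and Lemma 5 to $|\xi|\delta_0$. Since $N=O(k^2)$ and $\mathbb E|\xi|\to1$, (H1) gives
$$N\,\mathbb E\big[1\wedge|\xi|^2/k^2\big]=O(1),\qquad\mathbb E[|\xi|;|\xi|\le k]=1+O(1/\gamma).$$
By (H2), the function $x$ is uniformly integrable under the $m_n$. We can therefore choose $\varepsilon_n\to0$ with $\varepsilon_n\gamma\to\infty$ and $\gamma\,m_n(\varepsilon_n\gamma,\infty)\to0$.

Put $\kappa_n=\varepsilon_n^{1/5}$, and call an individual *large* if $|\xi|>\kappa_nk$. Then
$$\mathbb P(\text{large})=O(N^{-1}\kappa_n^{-2}),\qquad\mathbb E[|\xi|;\text{large}]\le\mathbb E[|\xi|;|\xi|>k]+O\big((\gamma\kappa_n)^{-1}\big)\to0.$$
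Hence the mean measure $m_n'$ of $\xi'=\xi1_{\{\text{not large}\}}$ also satisfies (H2).

Divide time by $\gamma$ and use the normalisation $N/\beta$. The first limit in (4) holds with $\psi/\beta$, because $\gamma\,m_n(\gamma T,\infty)\to0$. The second holds because, for fixed $H$ and large $n$,
$$\int_{[0,H]}x\,m_n'(dx)\le\mathbb E\Big[N\wedge\int_{[0,\gamma T]}x\,\xi(dx)\Big]\le\int x\,m_n(dx).$$
By Corollary 2 and Theorem 1(d), the limiting Laplace functional is $\exp\big(-x_0u_f(0)-\int\Phi(u_f(t))\,dt\big)$. This is the Laplace functional of $X_t\,dt$. Therefore
$$\bar A_n(t):=A(\gamma t)/N\ \Rightarrow\ \beta^{-1}\int_0^tX_s\,ds,\tag{14}$$
locally uniformly, since the limit is continuous. For each $T$, it follows that $A(\gamma T)=O_P(N)$ and, by (13), $\sup_{t\le\gamma T}G(t)=O_P(k)$.

**Step 2: the local birth rate is bounded.** For $s\ge0$, let $\chi_i(s)$ denote either $\xi_i'(s,\infty)$ or $1_{\{\zeta_i>s\}}$. Put $h_n(s)=\mathbb E\chi_i(s)$. These functions are nonincreasing. By (H2) and (H3), $h_n\to h$ in $L^1$ and at the continuity points of $h$ in $(0,\infty)$, where $h(s)$ is $m(s,\infty)$ or $\mathbb P(\zeta>s)$. Extend all these functions by zero to $s<0$. In both cases, for large $n$,
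$$\chi_i(0)\le\kappa_nk,\qquad N\,\mathbb E\chi_i(0)^2=O(k^2),\qquad h_n(0)=O(1).$$

Let $w_i\in[0,\chi_i(0)]$ be a function of the $i$-th life. The function may depend on $n$, but not on $i$. For every $M$,
$$\max_J\Big|\sum_{i\in J}(w_i-\mathbb Ew_i)\Big|=o_P(k),\tag{15}$$
where $J$ ranges over intervals in $[1,MN]$ of length at most $Mk$. To see this, apply Lemma 14 to $F_i(j)=k^{-1}w_i1_{\{j\le i<j+\varepsilon k\}}$. Each $J$ lies between two unions of boundedly many such windows that differ by one window. The resulting error is $O(\varepsilon k)+o_P(k)$, and $\varepsilon$ is arbitrary.

Choose $s_0>0$ with $m(s_0,\infty)>0$. Every individual born in $[t,t+s_0]$ contributes at least $\xi_i'(s_0,\infty)$ to $G(t+s_0)$. By (15), $Mk$ such births force $G(t+s_0)\ge(Mm(s_0,\infty)-o_P(1))k$. The bound on $G$ therefore gives
$$\sup_{t\le\gamma T}\#\{i:S_i\in[t,t+1]\}=O_P(k).\tag{16}$$

**Step 3: a uniform law of large numbers.** We claim that
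$$\sup_{t\le\gamma T}\Big|\sum_i\chi_i(t-S_i)-\sum_ih_n(t-S_i)\Big|=o_P(k).\tag{17}$$
It suffices to work on the event that $A(\gamma T)\le MN$ and the supremum in (16) is at most $Mk$. Fix $H\ge1$ and $\varepsilon>0$.

For ages at most $H$, partition $[0,H]$ into the $O(1/\varepsilon)$ intervals on which $\lfloor h_n/\varepsilon\rfloor$ is constant. On each interval, bound $\chi_i$ by its infimum and supremum there. By monotonicity, the means of these bounds differ by at most $\varepsilon$. The individuals whose ages lie in one interval have consecutive indices. So by (15), ages at most $H$ contribute at most $\varepsilon M(H+1)k+o_P(k)$ to (17).

For ages above $H$, put $j=A(t)$. For $i\le j$, the local bound gives $t-S_i\ge(j-i)/(Mk)-1$. The two sums in (17), restricted to these ages, are therefore at most $k\sum_iF_i(j)$ and $k\sum_i(\mathbb EF_i)(j)$ respectively, where
$$F_i(j)=\frac1k\,\chi_i\Big(H\vee\Big(\frac{j-i}{Mk}-1\Big)\Big)1_{\{i\le j\}},\qquad i,j\le MN.$$
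By monotonicity, $\sum_i\mathbb EF_i(j)\le CM\int_{H/2}^\infty h_n$ for every fixed $j$. By Lemma 14, both sums are at most $CMk\int_{H/2}^\infty h_n+o_P(k)$. Letting $n\to\infty$, then $\varepsilon\to0$, then $H\to\infty$ proves (17).

**Step 4: large individuals.** Let $G^*$ be their contribution to $G$. The expected contribution of the first $MN$ individuals to $\int G^*(t)\,dt$ is at most $MN\int x\,(m_n-m_n')(dx)=o(N)$. Thus
$$\int_0^{\gamma T}G^*(t)\,dt=o_P(N).\tag{18}$$

By the choice of $\varepsilon_n$, the first $MN$ individuals have only $o_P(k)$ children at ages above $\varepsilon_n\gamma$. By (16), individuals born before $\gamma T$ and within time $\varepsilon_n\gamma$ of one another have indices within $O_P(\varepsilon_nN)$. The probability that two large individuals among the first $MN$ have indices within $M\varepsilon_nN$ is $O(\varepsilon_n\kappa_n^{-4})\to0$. Hence, uniformly in $t\le\gamma T$,
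$$G^*(t)\le\max\{|\xi_i|:t-\varepsilon_n\gamma\le S_i\le t\}+o_P(k).\tag{19}$$

**Step 5: convergence of $G$.** Pass to a subsequence. Apply Skorokhod's representation theorem to $\bar A_n$, $L_n$ and the normalised bounds and errors in (16)–(19), for all integer $T$. Sample the rest of each population from its conditional law. We may then assume that, almost surely, (14) holds, $L_n\to L$, and (16)–(19) hold with $O,o$ in place of $O_P,o_P$. The rest of the proof is deterministic.

Put $\bar G_n(t)=G(\gamma t)/k$. Since $\int_0^\infty m(s,\infty)\,ds=\beta$, (14), (17) and (18) give
$$\bar G_n(t)\,dt\to X_t\,dt\quad\text{vaguely}.$$
Fix a continuity point $t>0$ of $X$, and put
$$D_n(\varepsilon)=\sup\{L_n(x)-L_n(y):\bar A_n(t-\varepsilon)\le x\le y\le\bar A_n(t+\varepsilon)\}.$$
The limit in (14) is continuous and $L$ has no negative jumps. So $\lim_{\varepsilon\downarrow0}\limsup_nD_n(\varepsilon)=0$.

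By (13), $\bar G_n$ decreases by at most $D_n(\varepsilon)$ between any two times in $[t-\varepsilon,t+\varepsilon]$. Comparing $\bar G_n(t_n)$ with its averages over $[t-\varepsilon,t-\varepsilon/2]$ and $[t+\varepsilon/2,t+\varepsilon]$ shows that
$$\bar G_n(t_n)\to X_t\quad\text{whenever }t_n\to t.$$

If $t_n',t_n''\to t$, then for large $n$ every individual born in $(\gamma t_n',\gamma t_n'']$ satisfies
$$(|\xi_i|-1)/k\le\bar G_n(t_n'')-\bar G_n(t_n')+2D_n(\varepsilon).$$
By (19), $G^*(\gamma t_n)=o(k)$. Together with (17), this gives
$$\frac1k\sum_{S_i\le\gamma t_n}m_n'(\gamma t_n-S_i,\infty)\to X_t\quad\text{whenever }t_n\to t.\tag{20}$$

**Step 6: the local birth rate.** Fix $t_n\to t$, and put $\alpha_n=k^{-1}\sum_i\delta_{S_i-\gamma t_n}$. By (16), these measures give uniformly bounded mass to unit intervals in $(-\infty,\gamma]$. Let $\alpha$ be any vague limit point on $\mathbb R$.

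For either choice of $\chi$, the $h_n$ are monotone on $[0,\infty)$ and have uniformly small integrated tails. Hence, along the corresponding subsequence,
$$h_n*\alpha_n(s)\to h*\alpha(s)\tag{21}$$
whenever $\alpha$ does not charge $s$ or the countably many discontinuities of $h(s-\cdot)$.

First take $h(s)=m(s,\infty)1_{\{s\ge0\}}$. Applying (20) at the times $t_n+s/\gamma$ gives $h*\alpha=X_t$ almost everywhere. The distributional derivative of $h$ is $\delta_0-m$, so $\alpha=m*\alpha$.

The Choquet–Deny theorem states that, for a non-lattice probability measure $m$, every bounded continuous solution of $F=m*F$ is constant. Apply it to $F=f*\alpha$, for each continuous compactly supported $f$. It follows that $\alpha$ is a multiple of Lebesgue measure. Since $\int h=\beta$, the multiple is $X_t/\beta$.

Now take $h(s)=\mathbb P(\zeta>s)1_{\{s\ge0\}}$, and use (21) at $s=0$. With (17), this gives $P_n(\gamma t_n)/k\to\eta X_t/\beta$, as claimed.

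Finally, a CBI process has no fixed discontinuities, so the finite-dimensional distributions converge. If $X$ is continuous, convergence along all sequences $t_n\to t>0$ is uniform convergence on compact subsets of $(0,\infty)$. ∎

## References

1. G. Barles and P. E. Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, *Asymptotic Anal.* 4 (1991).
2. W. Feller, *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed., Wiley, 1971.
3. A. Grimvall, On the convergence of sequences of branching processes, *Ann. Probab.* 2 (1974).
4. T. Jaisson and M. Rosenbaum, Rough fractional diffusions as scaling limits of nearly unstable heavy tailed Hawkes processes, *Ann. Appl. Probab.* 26 (2016).
5. I. Kaj and S. Sagitov, Limit processes for age-dependent branching particle systems, *J. Theoret. Probab.* 11 (1998).
6. O. Kallenberg, *Random Measures, Theory and Applications*, Springer, 2017, Ch. 4.
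7. A. Lambert and F. Simatos, Asymptotic behavior of local times of compound Poisson processes with drift in the infinite variance case, *J. Theoret. Probab.* 28 (2015).
8. A. Lambert, F. Simatos and B. Zwart, Scaling limits via excursion theory: interplay between Crump–Mode–Jagers branching processes and processor-sharing queues, *Ann. Appl. Probab.* 23 (2013).
9. J. Lamperti, The limit of a sequence of branching processes, *Z. Wahrsch. Verw. Gebiete* 7 (1967).
10. M. Ledoux and M. Talagrand, *Probability in Banach Spaces*, Springer, 1991.
11. O. Nerman, On the convergence of supercritical general (C-M-J) branching processes, *Z. Wahrsch. Verw. Gebiete* 57 (1981).
12. S. Sagitov, A key limit theorem for critical branching processes, *Stochastic Process. Appl.* 56 (1995).
13. E. Schertzer and F. Simatos, Height and contour processes of Crump–Mode–Jagers forests I–III, arXiv:1506.03192, 1807.09067, 2104.07424.
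14. A. Talarczyk, Large time behavior of critical marked Hawkes processes with heavy tailed marks and related branching particle systems, arXiv:2605.02420.
15. A. W. van der Vaart and J. A. Wellner, *Weak Convergence and Empirical Processes*, Springer, 1996, §§2.2–2.3.
16. W. Xu, Scaling limits for Crump–Mode–Jagers processes with immigration via stochastic Volterra equations, arXiv:1809.05931.
17. W. Xu, Diffusion approximations for self-excited systems with applications to general branching processes, arXiv:2101.01288.
18. W. Xu, Stochastic Volterra equations for the local times of spectrally positive stable processes, arXiv:2105.02349; see also arXiv:2411.15485.
19. W. Xu, Scaling limit theorems for multivariate Hawkes processes and stochastic Volterra equations with measure kernel, arXiv:2412.14459.
20. *A superprocess-based approach to rough CIR processes and Feller random measures*, arXiv:2610.05675.
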